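\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks=true,linkcolor=blue!42!black,citecolor=blue!42!black,urlcolor=blue!42!black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\title{\vspace{-8mm}Bootstrap percolation on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On which groups does bootstrap percolation have a phase transition?
Balogh, Peres and Pete asked whether the amenable groups are exactly those
for which every generating set and every threshold give critical density
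zero or one. We show that every non-amenable group has a Cayley graph with
critical density strictly between zero and one, and that so does a group of
quadratic growth. We then find the dividing line among groups of polynomial
growth. With multiple edges allowed, all critical densities are zero or one
exactly when the group is finite-by-nilpotent or virtually cyclic. In
particular Schonmann's theorem extends to every Cayley graph of a nilpotent
group. There the infection time is bounded by a tower of exponentials whose
height is less than the Hirsch length.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $G$ be a finitely generated group. A \emph{weighted generating set} is a
function $w:G\setminus\{1\}\to\{0,1,2,\ldots\}$, with $w(s)=w(s^{-1})$, whose
support $S$ is finite and generates $G$. Its Cayley graph joins $x$ to $xs$
by $w(s)$ edges and has degree $D=\sum_s w(s)$. The graph is \emph{ordinary}
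if $w\le1$. Make each site a \emph{seed} with probability $p$, independently,
and let $A_0$ be the set of seeds. Given a threshold $k\ge1$, obtain $A_{t+1}$
from $A_t$ by adding every site with at least $k$ edges to $A_t$. The sites
of $A_t$ are \emph{infected} at time $t$ and the others are \emph{healthy}.
With $A_\infty=\bigcup_tA_t$, put
\[
 p_c(G,w,k)=\inf\{p:\PP_p(A_\infty=G)=1\}.
\]
We call this critical density \emph{trivial} if it equals zero or one.
The \emph{majority rule} is the case $k=\lceil D/2\rceil$.

On $\ZZ^d$ with its usual generators, $p_c=0$ for $k\le d$ and $p_c=1$ for
$k>d$, by theorems of van Enter~\cite{vE} and Schonmann~\cite{Schonmann}.
Koval and Peres~\cite{KP} showed how late this takes effect. Under the
majority rule on a torus of high dimension $d$, the critical density falls
from one half to zero only as the side grows to a tower of height $d$.
Which feature of the lattice makes it reach zero in the end? On a regular
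tree it need not~\cite{CLR}. Balogh, Peres and Pete~\cite{BPP} asked whether
a group is amenable if and only if its critical density is trivial for every
ordinary Cayley graph and every threshold.

We settle both directions of their question. For polynomial growth we also
find the property that takes the place of amenability. A group is
\emph{finite-by-nilpotent} if its quotient by some finite normal subgroup is
nilpotent.

\begin{theorem}[The dividing line]\label{thm:main}
For a finitely generated group $G$ of polynomial growth the following are
equivalent.
\begin{enumerate}
\item[(i)] The critical density $p_c(G,w,k)$ is trivial for all $w$ and $k$.
\item[(ii)] For every $m\ge1$, the critical density is trivial on every
ordinary Cayley graph of $G\times\ZZ/m\ZZ$ at every threshold.
\item[(iii)] The group $G$ is finite-by-nilpotent or virtually cyclic.
\end{enumerate}
\end{theorem}

For example, the Heisenberg group satisfies these conditions and
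$\ZZ^2\rtimes\{\pm1\}$ does not. Thus a subgroup of index two can behave
differently from the whole group.

\begin{theorem}[Amenability]\label{thm:amenable}
Every finitely generated non-amenable group has an ordinary Cayley graph on
which the majority rule has $0<p_c<1$. The same holds for a Cayley graph of
degree four of a group containing $\ZZ^2$ with index four.
\end{theorem}

The second graph is amenable and has the same degree, threshold and
large-scale geometry as the square lattice. Hence the answer to the question
of Balogh, Peres and Pete is negative. On a related graph the final density
jumps at $p_c$ (Proposition~\ref{prop:jump}).

Theorem~\ref{thm:main} combines the next two results. Put $\exp_0(x)=x$ and
$\exp_{j+1}(x)=e^{\exp_j(x)}$. The \emph{Hirsch length} of a finitely
generated nilpotent group is the sum of the ranks of its lower central
factors.

\begin{theorem}[Nilpotent groups]\label{thm:nil}
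Let $T$ be a finite normal subgroup of $G$ such that $G/T$ is torsion-free
nilpotent of Hirsch length $h\ge1$. Let $D'$ be the total weight of the
generators outside $T$. Then $p_c(G,w,k)=0$ if $k\le D'/2$, and
$p_c(G,w,k)=1$ otherwise. In the first case there is $C=C(G,w)$ such that
\begin{equation}\label{eq:time}
 \PP_p(1\notin A_t)\le\exp(-t^{1/C})
 \qquad\text{for } 0<p\le1/2 \text{ and } t\ge\exp_{h-1}(p^{-C}).
\end{equation}
\end{theorem}

The height $h-1$ is also that of the critical length for the majority rule
on $\ZZ^h$~\cite{CM}. A \emph{crystallographic group} of dimension $n$ is a
discrete cocompact group of isometries of $\RR^n$.

\begin{theorem}[Groups with a rotation]\label{thm:rot}
Let $G$ be finitely generated. Suppose some subgroup of $G$ maps onto a
crystallographic group of dimension at least two that does not consist of
translations alone. Then statements (i) and (ii) of Theorem~\ref{thm:main}
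both fail for $G$.
\end{theorem}

No growth assumption is made here. For instance, $\ZZ\wr\ZZ$ is covered
because it maps onto $\ZZ\wr(\ZZ/2\ZZ)$. We do not classify all amenable
groups of superpolynomial growth, and our results say nothing about
$(\ZZ/2\ZZ)\wr\ZZ$ or the Grigorchuk group. Nor do we decide when the cyclic
factor in (ii) can be omitted.

\subsection*{Where the dividing line comes from}
Let $G$ be torsion-free nilpotent and $k\le D/2$. A site $x$ that stays
healthy has two opposite neighbours $xs$ and $xs^{-1}$ that stay healthy.
Minimize a slowly varying function over the surviving set. Near the minimum,
a generator along which the function is steep cannot supply such a pair. So
either the gradient is almost zero, or a large piece of the surviving set
lies in a coset of a smaller subgroup. Induction excludes the second case. In
the first, translating the function hardly changes its minimum value. This
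lets us slide a large hole in the surviving set wherever we like.

A rotation spoils the argument. The edges at different sites are then rotated
copies of one another, and at some sites more than half of them may point
forwards. Heavy edges tie sites into small clusters that can share this
surplus. We choose generators for which two opposite directions are stable,
so that sparse seeds leave an infinite healthy set. Another direction remains
unstable, and this rules out finite healthy sets.

\subsection*{Earlier work}
Balogh, Peres and Pete~\cite{BPP} found a non-trivial critical density for
groups containing a free subgroup of rank two. They also proved $p_c>0$ for
the majority rule on non-amenable regular graphs. The first half of
Theorem~\ref{thm:amenable} is a short deduction from their isoperimetric
argument and a theorem of Thom~\cite{Thom}. The example in the second half
realizes the bidirectional oriented percolation model, studied by
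Hartarsky~\cite{Hartarsky}, as a majority rule.

For $G=\ZZ^d$ the dichotomy in Theorem~\ref{thm:nil} is known. It follows from
work of Gravner and Griffeath~\cite{GG} in the plane and of Balister,
Bollob\'as, Morris and Smith~\cite{BBMS} in general. Induction on the
dimension goes back to Schonmann. Extreme sites and repeated trials for a
nucleus are used as in~\cite[\S3]{KP}. Our proof builds no droplets. The
sliding argument that replaces them is a discrete form of Bony's propagation
of maxima~\cite{Bony}, and the condition on opposite neighbours comes from
Bowditch's diffuse groups~\cite{Bowditch}. Lemma~\ref{lem:toom} adapts the
cycles used by Swart, Szab\'o and Toninelli~\cite{SST} for Toom's
theorem~\cite{Toom}. Hartarsky and Szab\'o~\cite{HS} applied such contours to
bootstrap percolation on $\ZZ^d$.

Section~\ref{sec:forts} proves Theorem~\ref{thm:amenable}. The two halves of
the classification are in Sections~\ref{sec:nil} and~\ref{sec:rot}, which can
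be read in either order.

\section{Forts}\label{sec:forts}
A \emph{fort} is a nonempty set in which every site has fewer than $k$ edges
leaving the set. A fort without seeds stays healthy. Conversely, the set of
sites that stay healthy is empty or a fort. Every connected component of a
fort is a fort.

\begin{lemma}[Finite forts]\label{lem:forts}
We have $p_c=1$ if and only if there is a finite fort.
\end{lemma}
\begin{proof}
For $p<1$ a finite fort is free of seeds with positive probability. If there
is no finite fort, a site that stays healthy starts an infinite self-avoiding
path without seeds. The expected number of such paths of length $n$ from a
given site is at most $(|S|(1-p))^n$. Hence $p_c\le1-1/|S|$.
\end{proof}

\subsection{Non-amenable groups and a planar example}
Let $q_c\in(0,1)$ be the critical density of oriented site percolation
on $\ZZ^2$.

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
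Thom~\cite{Thom} proved that a finitely generated non-amenable group has
finite symmetric generating sets of arbitrarily small spectral radius. Take
one with spectral radius at most $1/4$, and discard the identity if it is
present. Applying the spectral bound to an indicator function shows that
every finite set $A$ has at least $3D|A|/4$ edges leaving it. Thus $A$ is not
a fort for the majority rule, and $p_c<1$. Also $A$ spans at most $D|A|/8$
edges.

At every infected site other than a seed, choose $k$ edges to sites infected
earlier. If $1\in A_\infty$, the sites reached from $1$ along chosen edges
form a finite connected set $A$. It spans $k\ge D/2$ distinct edges for each
of its sites that is not a seed. Hence at least $3|A|/4$ of its sites are
seeds. At most $(eD)^n$ connected sets of size $n$ contain $1$, so
\[
 \PP_p(1\in A_\infty)\le\sum_{n\ge1}(2eD\,p^{3/4})^n<1
\]
for small $p$. This gives $p_c>0$.

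For the second assertion take $G=(\ZZ^2\rtimes\{\pm1\})\times\ZZ/2\ZZ$. It is
generated by the four involutions $(0,-1,0)$, $(0,-1,1)$, $(e_1,-1,0)$ and
$(e_2,-1,0)$. The neighbours of $(x,\sigma,\varepsilon)$ are
\[
 (x,-\sigma,0),\quad (x,-\sigma,1),\quad
 (x+\sigma e_1,-\sigma,\varepsilon),\quad (x+\sigma e_2,-\sigma,\varepsilon),
\]
and $k=2$. Call the four sites with first coordinate $x$ the \emph{cell} of
$x$. The cells along a doubly infinite path with steps $e_1$ and $e_2$ form a
fort (Figure~\ref{fig:fort}). If $(1-p)^4>q_c$, such a path of cells without
seeds exists with positive probability. So $p_c>0$.

Suppose there were a finite fort. Among the cells it meets, choose one
maximizing $x_1+x_2$. The two sites of this cell with $\sigma=1$ have two
neighbours outside the fort, so they are not in it. The other two sites then
also have two neighbours outside it. This is a contradiction, and $p_c<1$.
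\end{proof}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=10mm,y=9mm,font=\footnotesize]
\draw (-1,0)--(8,0) (-1,1)--(8,1);
\foreach \a in {0,3,6}{
  \draw[blue!55!black,very thick] (\a,0)--(\a+1,0)--(\a,1)--(\a+1,1)--cycle;
  \draw[dashed,gray] (\a,0)--(\a-.55,-.5) (\a,1)--(\a-.55,1.5)
                     (\a+1,0)--(\a+1.55,-.5) (\a+1,1)--(\a+1.55,1.5);
  \foreach \y in {0,1}{
    \filldraw[fill=white,thick] (\a,\y) circle (2.4pt);
    \fill (\a+1,\y) circle (2.6pt);}
}
\node at (.5,-.8) {$x-e_2$};
\node at (3.5,-.8) {$x$};
\node at (6.5,-.8) {$x+e_1$};
\end{tikzpicture}
\caption{Three cells along an oriented path. Solid sites have $\sigma=1$.
Each site has just one edge (dashed) leaving the fort, whichever way the path
turns.}
\label{fig:fort}
\end{figure}

\subsection{A discontinuous transition}
Let $r$ be the quarter-turn of $\ZZ^2$ and put
$U=\{(0,1),(1,1),(1,0),(1,-1)\}$. In the \emph{spiral model} on $\ZZ^2$, a
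site $x$ becomes infected when $x+r^iU$ is entirely infected for some $i$.
Suppose sites start healthy with probability $q$. Toninelli and
Biroli~\cite{TB} proved that the final healthy density is zero for $q<q_c$ and
positive for $q\ge q_c$.

\begin{proposition}[A jump]\label{prop:jump}
On $\ZZ^2\rtimes\langle r\rangle$ give weight four to $r^{\pm1}$ and weight
one to each involution $ar^2$ with $a\in U$. Take $k=4$. Then
$p_c=1-q_c^{1/4}$, and the final healthy density is positive at $p=p_c$.
\end{proposition}
\begin{proof}
Let the cell of $x\in\ZZ^2$ be $x\langle r\rangle$. One infected site in a
cell infects the rest of it. The four edges of weight one at $xr^i$ lead to
the cells of $x+r^iU$. A cell without seeds is therefore eventually infected
exactly when, for some $i$, all four of those cells are infected before it.
Thus the final set of infected cells is that of the spiral model with
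$q=(1-p)^4$.
\end{proof}

\section{Nilpotent groups}\label{sec:nil}
Let $S$ be a finite symmetric subset of a torsion-free nilpotent group, with
$1\notin S$. Write $B_S(n)$ for the set of products of at most $n$ elements of
$S$. A site $x$ is \emph{$S$-held} in a set $Z$ if $xs$ and $xs^{-1}$ both lie
in $Z$ for some $s\in S$. Call $x$ \emph{$(S,n)$-blocked} if there is a set
$Z\ni x$ such that every site of $Z\cap xB_S(n)$ is $S$-held in $Z$ and is not
a seed. This event is determined by the seeds in $xB_S(n)$ and is decreasing
in them. Its probability $\theta_S(n)$ is nonincreasing in $n$, and
$\theta_\varnothing(n)=0$.

\begin{proposition}[No blocked sites]\label{prop:blocked}
Suppose $\langle S\rangle$ has Hirsch length $h\ge1$. There is $C=C(S)$ such
that $\theta_S(n)\le\exp(-n^{1/C})$ for $0<p\le1/2$ and
$n\ge\exp_{h-1}(p^{-C})$.
\end{proposition}

Until this is proved we work in $\Gamma=\langle S\rangle$, write $B(n)=B_S(n)$
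and let $|g|$ be the word length. Constants depend only on $S$. Let $\cS$ be
the family of symmetric subsets of $S$ that generate a subgroup of infinite
index in $\Gamma$. These subgroups have Hirsch length less than $h$.

\subsection{A maximum principle}
For $F:\Gamma\to\RR$ put $\nabla_sF(g)=F(gs)-F(g)$.

\begin{lemma}[A small gradient at the minimum]\label{lem:max}
There is $r_0$ with the following property. Let $r\ge r_0$ be an integer, let
$\varepsilon>0$, and let $x$ minimize $F$ over a set $Z$. Suppose that
\begin{enumerate}
\item[(a)] every site of $Z\cap xB(r)$ is $S$-held in $Z$ and is not a seed;
\item[(b)] $x$ is not $(S',r)$-blocked for any $S'\in\cS$;
\item[(c)] $|\nabla_sF(gs')-\nabla_sF(g)|\le\varepsilon$ for all $g\in xB(r)$
and $s,s'\in S$.
\end{enumerate}
Then $|\nabla_sF(x)|\le(10r)^{|S|}\varepsilon$ for every $s\in S$.
\end{lemma}
\begin{proof}
Choose $r_0\ge1$ so that, whenever $S'\subset S$ is symmetric and generates a
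subgroup of finite index, each $s\in S$ has a power $s^j\in B_{S'}(r_0)$ with
$1\le j\le r_0$.

By (c), each $\nabla_sF$ differs from its value at $x$ by at most
$r\varepsilon$ on $xB(r)$. Taking $s'=s^{-1}$ in (c) gives
$|\nabla_sF(x)+\nabla_{s^{-1}}F(x)|\le\varepsilon$. Put
$a_s=\max\{|\nabla_sF(x)|,|\nabla_{s^{-1}}F(x)|\}$. These numbers take at most
$|S|/2$ values. So for some $\delta=(10r)^j\varepsilon$ with $1\le j\le|S|$,
none of them lies in $(\delta,10r\delta]$. Let $S'=\{s:a_s\le\delta\}$. It
suffices to show that $S'=S$.

For $s\in S'$ we have $|\nabla_sF|\le2\delta$ on $xB(r)$. Hence
\begin{equation}\label{eq:flat}
 |F(y)-F(x)|\le2r\delta\qquad(y\in xB_{S'}(r)).
\end{equation}
For $s\notin S'$, one of the two elements $\tilde s\in\{s,s^{-1}\}$ satisfies
\begin{equation}\label{eq:steep}
 \nabla_{\tilde s}F\le-10r\delta+(r+1)\varepsilon\le-9r\delta
 \qquad\text{on } xB(r).
\end{equation}
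Suppose there is such an $s$. Then $F(x\tilde s^{\,j})\le F(x)-9r\delta$ for
$1\le j\le r$. By~\eqref{eq:flat} none of these powers lies in $B_{S'}(r)$, so
$S'\in\cS$.

Now let $y\in Z\cap xB_{S'}(r)$. For every $s\notin S'$, the two displays give
$F(y\tilde s)<F(x)$, and hence $y\tilde s\notin Z$. The generator that holds
$y$ must therefore belong to $S'$. Thus $x$ is $(S',r)$-blocked, contrary
to~(b).
\end{proof}

\subsection{Sliding a hole}
We use the exponential coordinates of the Malcev completion of $\Gamma$, in a
basis adapted to the lower central series. They assign to $g\in\Gamma$ real
numbers $g_1,\ldots,g_h$, where the $i$th coordinate has an integer weight
$d_i\ge1$. The identity has coordinates zero and $(g^{-1})_i=-g_i$. By the
Campbell--Hausdorff formula, $(gg')_i$ is a polynomial in the coordinates of
$g$ and $g'$ whose monomials have total weight at most $d_i$~\cite{CG}. By
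Guivarc'h's theorem~\cite{Guivarch}, $|B(n)|$ grows polynomially and there is
an integer $C_0$ such that
\begin{equation}\label{eq:box}
 C_0^{-1}|g|\le\max_i|g_i|^{1/d_i}\le C_0|g|\qquad(g\in\Gamma).
\end{equation}

Put $K=C_0+1$ and $\gamma=1/(4|S|)$. Call $y$ \emph{$n$-clear} if no site of
$yB(Kn)$ is $(S',\lfloor n^\gamma\rfloor)$-blocked for any $S'\in\cS$. This
event is increasing and is determined by the seeds in $yB(2Kn)$.

\begin{lemma}[Halving the distance]\label{lem:half}
There is $n_1$ such that the following holds for integers $n\ge n_1$. Suppose
$y$ is $n$-clear, and every site of $Z\cap yB(2Kn)$ is $S$-held in $Z$ and is
not a seed. If $Z$ meets $yB(n)$, then it meets $yB(n/2)$.
\end{lemma}
\begin{proof}
By left translation take $y=1$. Write $\bar g=(g_i/n^{d_i})_{i\le h}$ and set
\[
 F(g)=\sum_i\bar g_i^{\,2},\qquad F_a(g)=F(ga^{-1}),\qquad
 \mu(a)=\min_{z\in Z}F_a(z).
\]
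The minimum exists by~\eqref{eq:box}. The bound on the weights shows that
$F(gs'sa^{-1})$ is a polynomial in $\bar g,\bar s',\bar s,\bar a$ with degree
and coefficients bounded independently of $n$. In the difference
$\nabla_sF_a(gs')-\nabla_sF_a(g)$, only monomials involving both $\bar s$ and
$\bar s'$ remain. These two vectors are $O(1/n)$ for $s,s'\in S$, while
$\bar g$ and $\bar a$ are bounded for $g,a\in B(2Kn)$. So for such $g$ and $a$
the difference is at most $C_1n^{-2}$ in absolute value.

Let $a\in B(n)$ satisfy $\mu(a)\le1$, and let $z$ attain this minimum.
By~\eqref{eq:box} we have $|za^{-1}|\le C_0n$, so $z\in B(Kn)$.
Lemma~\ref{lem:max} applies to $F_a$ at $z$, with $r=\lfloor n^\gamma\rfloor$
and $\varepsilon=C_1n^{-2}$. For each $s\in S$ it gives
\begin{equation}\label{eq:slide}
 \mu(as)\le F_{as}(z)=F_a(zs^{-1})
 \le\mu(a)+(10n^\gamma)^{|S|}C_1n^{-2}\le\mu(a)+n^{-3/2},
\end{equation}
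once $n$ is large.

Start from a site $a\in Z\cap B(n)$, where $\mu(a)=0$, and follow a geodesic
to the identity. There are at most $n$ steps, all inside $B(n)$.
By~\eqref{eq:slide} the value of $\mu$ stays at most $n^{-1/2}$ along the way.
Hence some $z\in Z$ has $|z_i|\le n^{d_i-1/4}$ for every $i$. For large $n$,
\eqref{eq:box} gives $|z|\le n/2$.
\end{proof}

\subsection{One exponential for each subgroup}
\begin{proof}[Proof of Proposition~\ref{prop:blocked}]
We use induction on $h$. If $h=1$, then $\cS=\{\varnothing\}$ and every site
is $j$-clear for every $j$. If $h\ge2$, apply the induction hypothesis to the
members of $\cS$ and take a union bound over $B(Kj)$. In both cases we obtain
a constant $c>0$ and an integer $n_0\ge n_1$ such that
\begin{equation}\label{eq:clear}
 \PP_p(y\text{ is not $j$-clear})\le e^{-j^c}\quad(j\ge n_0),
 \qquad \sum_{j\ge n_0}e^{-j^c}\le\tfrac12 .
\end{equation}
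For a constant $C_2$ we may take $n_0\le C_2$ when $h=1$, and
$n_0\le\exp_{h-2}(p^{-C_2})$ when $h\ge2$.

Put $\beta=p^{|B(n_0)|}/2$. Let $n\ge\beta^{-4}$ be an integer and put
$m=\lceil\sqrt n\,\rceil$, so that $m\ge n_0$. Call $y$ a \emph{nucleus} if
$yB(n_0)$ consists of seeds and $y$ is $j$-clear for all $n_0\le j\le m$. By
Harris's inequality and~\eqref{eq:clear}, this has probability at least
$\beta$. It is determined by the seeds in $yB(2Km)$. On a geodesic of length
$n$ from the identity, choose at least $\sqrt n/(10K)$ sites at spacing $5Km$.
They are nuclei independently. Except with probability
\begin{equation}\label{eq:fail}
 \exp\{-n^{1/4}/(10K)\}+|B(n)|\sum_{j\ge m}e^{-j^c},
\end{equation}
one of them, say $y$, is a nucleus and is also $j$-clear for every $j\ge m$.

Suppose that on this event a set $Z$ shows the identity to be
$(S,3Kn)$-blocked. Let $j$ be the distance from $y$ to $Z$. Then $j\le n$
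because $1\in Z$, and $j>n_0$ because $yB(n_0)$ consists of seeds. Since
$yB(2Kj)\subset B(3Kn)$, Lemma~\ref{lem:half} gives a site of $Z$ within
distance $j/2$ of $y$. This contradicts the choice of $j$.

Thus $\theta_S(3Kn)$ is at most~\eqref{eq:fail}. Polynomial growth and the
bound on $n_0$ give $3K\lceil\beta^{-4}\rceil\le\exp_{h-1}(p^{-C})$ for large
$C$. Since $\theta_S$ is nonincreasing, the proposition follows after
increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
Put $\Gamma=G/T$ and let $\bar S$ be the image of $S\setminus T$. Suppose
first that $k\le D'/2$. Call a coset a seed if all its sites are seeds, which
has probability $p^{|T|}$. Run the following process on $B_{\bar S}(n)$,
keeping all other cosets healthy. A coset $x$ becomes infected when, for every
$s\in\bar S$, at least one of $xs$ and $xs^{-1}$ is infected. The generators
outside $T$ fall into inverse pairs of equal weight. So each site of such a
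coset has at least $D'/2$ edges to infected cosets. By induction, every coset
infected after $t$ rounds lies in $A_t$.

This process stops within $|B_{\bar S}(n)|$ rounds. If the identity is still
healthy, the healthy cosets show that it is $(\bar S,n)$-blocked. Taking $n$
to be a small power of $t$ in Proposition~\ref{prop:blocked}
gives~\eqref{eq:time}. In particular $p_c=0$.

Now suppose $k>D'/2$. The generators outside $T$, with their weights, define
a Cayley graph of $\Gamma$ of degree $D'$. Since $\Gamma$ is amenable, some
finite set $A\subset\Gamma$ has fewer than $|A|$ edges leaving it. As long as
some site has at least $k$ edges leaving the current set, delete it. Each
deletion lowers the number of leaving edges by at least $2k-D'\ge1$, so we
cannot delete all of $A$. The preimage in $G$ of what remains is a finite
fort.
\end{proof}

\section{Groups with a rotation}\label{sec:rot}
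\subsection{Two opposite stable directions}
Fix a Cayley graph and a threshold $k$. Call a real function $f$ on the sites
\emph{stable} if it has bounded increments along edges and there is $R$ with
the following property. Every site $x$ lies in a set $C(x)$, all within
distance $R$ of $x$, such that each site of $C(x)$ has fewer than $k$ edges
leaving
\[
 C(x)\cup\{z:f(z)\ge f(x)+1\}.
\]

\begin{lemma}[A closed walk through the seeds]\label{lem:toom}
If $f$ and $-f$ are both stable, then $p_c>0$.
\end{lemma}
\begin{proof}
Take a common $R$, and \emph{mark} every site within distance $R$ of a seed.
Let $y$ be an unmarked site that is infected at time $\tau(y)<\infty$.
Consider a site of $C(y)$ with least infection time. It is not a seed, so it
has $k$ edges to sites infected earlier, and these sites lie outside $C(y)$.
One of them, say $y^+$, has $f(y^+)\ge f(y)+1$. In the same way $-f$ gives a
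site $y^-$ with $f(y^-)\le f(y)-1$. Both are within distance $R+1$ of $y$ and
are infected before $y$.

Suppose $1\in A_\infty$. A \emph{tour} is a walk in $A_\infty$ from $1$ to
$1$, with steps of length at most $2R+2$, in which $\nu\ge1$ positions are
flagged. Between each two consecutive flagged positions, exactly one step is
designated a \emph{fork}. Every other step of the walk must increase $f$ by at
least one. The walk of length zero, with its only position flagged, is a
tour. Apply the following operations as long as possible.
\begin{itemize}
\item If a flagged position carries an unmarked site $y$, replace it by
$y,y^+,y^-,y$. Of these four positions flag the middle two, and make the step
between them a fork.
\item If two flagged positions carry the same site, delete the part of the
walk between them and merge them into one flagged position.
\end{itemize}
Each operation produces a tour and decreases the sum of $3^{\tau(y)}$ over the
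flagged positions. So we reach a tour whose $\nu$ flagged sites are distinct
and marked.

This tour has $\nu-1$ forks, and each lowers $f$ by at most a constant $L$.
The walk is closed, so its length is at most $(L+1)\nu$. The number of walks
from $1$ with this length bound, steps of length at most $2R+2$ and $\nu$
flags is at most $A^\nu$, for a constant $A$. Let $V$ be the size of a ball of
radius $2R$. Any $\nu$ distinct sites include at least $\nu/V$ at pairwise
distance greater than $2R$, and these are marked independently. For small $p$
we conclude that
\[
 \PP_p(1\in A_\infty)\le\sum_{\nu\ge1}A^\nu(Vp)^{\nu/V}<1.\qedhere
\]
\end{proof}

\subsection{Choosing the generators}
\begin{proposition}[A graph of degree ten]\label{prop:ten}
Suppose $H$ maps onto a crystallographic group of dimension $n\ge2$ that does
not consist of translations alone. Then some subgroup $H_0$ of $H$ has a
weighted generating set of degree ten and a threshold $k\in\{3,5\}$ for which
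$0<p_c<1$.
\end{proposition}
\begin{proof}
Write the isometry associated with $g\in H$ as $z\mapsto R(g)z+v(g)$, so that
$v(gg')=v(g)+R(g)v(g')$. By Bieberbach's theorem the linear parts form a
finite group and the translations form a lattice $\Lambda$ of full rank.
Choose $b\in H$ with $\rho=R(b)\ne I$, and let $t\ge2$ be the order of $\rho$.

Take a nonzero vector $u'$ in the image of $\rho-I$. Then
\begin{equation}\label{eq:sum}
 \sum_{i=0}^{t-1}u'\cdot\rho^iz=0\qquad(z\in\RR^n).
\end{equation}
Since $n\ge2$, there is $y\ne0$ orthogonal to $u'$. Choose $u$ with
$u\cdot\rho^iy\ne0$ for all $i$, and put
\[
 f(x)=u\cdot v(x),\qquad f'(x)=u'\cdot v(x),\qquad
 M=(|u|+|u'|)\max_{|j|\le t}|v(b^j)|.
\]
Both functions change by at most $M$ from $x$ to $xb^j$ when $|j|\le t$.

We choose $v_1,v_2\in v(b)+\Lambda$ such that, for all $i$ and $j=1,2$,
\begin{enumerate}
\item[(a)] $u\cdot\rho^iv_1$ and $u\cdot\rho^iv_2$ have opposite signs;
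\item[(b)] $u'\cdot v_j>0$;
\item[(c)] $|u\cdot\rho^iv_j|\ge M+1$ and $|u'\cdot\rho^iv_j|\ge M+1$.
\end{enumerate}
To do so, take a direction close to $y$ and a direction close to $-y$, each
with positive inner product with $u'$ and neither orthogonal to any
$\rho^{-i}u'$. Sufficiently distant points of $v(b)+\Lambda$ in narrow cones
about these two directions satisfy (a)--(c). Let $s_j\in H$ have $R(s_j)=\rho$
and $v(s_j)=v_j$.

Put $H_0=\langle b,s_1,s_2\rangle$. Give weight three to $b$ and to $b^{-1}$,
and weight one to each of $s_1^{\pm1},s_2^{\pm1}$, adding the weights if
elements coincide. Call the corresponding edges \emph{heavy} and \emph{light}.
A site $x$ has \emph{type} $i\in\ZZ/t\ZZ$ if $R(x)=\rho^i$. The types increase
by one along $x,xb,xb^2,\ldots$. At a site of type $i$, the four light edges
change $v$ by
\[
 \rho^iv_1,\qquad\rho^iv_2,\qquad-\rho^{i-1}v_1,\qquad-\rho^{i-1}v_2 .
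\]
By (c), each of them changes both $f$ and $f'$ by at least $M+1$ in absolute
value. By (a), at every site two light edges raise $f$ and two lower it.

Let $a_i$ be the number of $j$ with $u'\cdot\rho^iv_j>0$. At type $i$ exactly
$2+a_i-a_{i-1}$ light edges raise $f'$. We have $a_0=2$ by (b), while
\eqref{eq:sum} shows that some $a_i$ is smaller. This periodic sequence is not
constant. So at some type at least three light edges raise $f'$, and at some
type at least three lower it.

\emph{Suppose $b$ has finite order.} Take $k=3$. Here $b^t$ acts as a
translation of finite order, hence as the identity. So $f$ and $f'$ differ by
at most $M$ from their values at $x$ throughout $x\langle b\rangle$. Take
$C(x)=x\langle b\rangle$. At each of its sites, only the two light edges that
lower $f$ can leave $C(x)\cup\{f\ge f(x)+1\}$. Thus $f$ is stable, and so is
$-f$ by the same argument.

A fort containing $x$ contains all of $x\langle b\rangle$, because three heavy
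edges may not leave it. If the fort is finite, choose $x$ in it to maximize
$f'$. Some site of $x\langle b\rangle$ has three light edges that raise $f'$,
and all three leave the fort. So there is no finite fort.

\emph{Suppose $b$ has infinite order.} Take $k=5$. Let $C(x)$ be a segment
$xb^{-i},\ldots,xb^{t-i}$, with $0\le i<t$, whose two ends have a type at
which at least three light edges raise $f'$. Count the edges that leave
$C(x)\cup\{f'\ge f'(x)+1\}$. An interior site has at most its four light
edges. An end has at most three heavy edges and one light edge. Thus $f'$ is
stable. Using a type at which at least three light edges lower $f'$ shows that
$-f'$ is stable.

Suppose there is a finite fort, and choose $x$ in it to maximize $f$. The
vector $v(b^t)$ is fixed by $\rho$, so $f(zb^t)-f(z)$ is the same for all
$z\in H_0$. Hence $f\ge f(x)-M$ on one of the two rays
$(xb^j)_{j\ge0}$ and $(xb^{-j})_{j\ge0}$. Follow this ray until it is about
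to leave the fort. At that site three heavy edges leave the fort, and so do
the two light edges that raise $f$. This makes five, a contradiction.

In both cases Lemmas~\ref{lem:toom} and~\ref{lem:forts} give $0<p_c<1$.
\end{proof}

\subsection{Passing to the whole group}
\begin{proof}[Proof of Theorem~\ref{thm:rot}]
Let $H_0,w,k$ be given by Proposition~\ref{prop:ten}. Take any weighted
generating set $w_0$ of $G$ and an integer $J$ larger than its degree. Put
$w'=Jw+w_0$ and $k'=Jk$. A fort in $H_0$ is a fort for $(w',k')$, since each
of its sites has at most $J(k-1)+J-1$ edges leaving. Hence $p_c(G,w',k')>0$.
Conversely, a fort for $(w',k')$ that contains the identity meets $H_0$ in a
fort for $(w,k)$. So there is no finite fort, and (i) fails.

For (ii), take an odd $m\ge3$ larger than all the weights $w'(s)$. Choose sets
$E_s\subset\ZZ/m\ZZ$ with $|E_s|=w'(s)$ and $E_s=-E_s=E_{s^{-1}}$. The
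elements $(s,a)$ with $a\in E_s$, together with $(1,\pm1)$, define an ordinary
Cayley graph of $G\times\ZZ/m\ZZ$. Use the threshold $k'$. A finite fort would
project to a finite fort in $G$, so $p_c<1$. The preimage of a fort in $G$ is
a fort. Each fibre contains a seed with probability $1-(1-p)^m$, independently
of the other fibres. This is below $p_c(G,w',k')$ for small $p$, so $p_c>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (iii) passes from $G$ to $G\times\ZZ/m\ZZ$. To show that it implies
(i) and (ii), it therefore suffices to prove (i). A finite group is itself a
fort. If $G$ is infinite and virtually cyclic, every site is separated from
infinity by infinitely many disjoint sets of bounded size. For $p>0$ one of
them almost surely consists of seeds. Then every fort without seeds has finite
components, so $p_c=0$ unless there is a finite fort. If $G$ is infinite and
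finite-by-nilpotent, let $T$ be the preimage of the finite torsion subgroup of
the nilpotent quotient and apply Theorem~\ref{thm:nil}.

Now suppose (iii) fails. By Gromov's theorem~\cite{Gromov}, $G$ has a
torsion-free nilpotent normal subgroup $N$ of finite index. Let $N_i$ consist
of the elements of $N$ with a positive power in the $i$th term of its lower
central series. These subgroups are normal in $G$, the factors $N_i/N_{i+1}$
are free abelian, and $N_{c+1}=\{1\}$ for some $c$. Put
$A=N/N_2\cong\ZZ^n$. Iterated commutators give surjections
\begin{equation}\label{eq:comm}
 (A\otimes\QQ)^{\otimes i}\longrightarrow(N_i/N_{i+1})\otimes\QQ
\end{equation}
that commute with conjugation by $G$. For $i\ge2$ they are alternating in the
first two factors. If $n\le1$, it follows that $N=A$ is cyclic, which we have
excluded. So $n\ge2$.

If $G$ acted trivially on $A$, then by~\eqref{eq:comm} it would act trivially
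on every $N_i/N_{i+1}$. The $c$th term of the upper central series of $G$
would then contain $N$ and have finite index. By Baer's theorem~\cite{Baer},
the $(c+1)$st term of the lower central series of $G$ would be finite. This
too is excluded.

Finally, $G/N_2$ is an extension of $A$ by the finite group $G/N$. Since
$H^2(G/N;A\otimes\RR)=0$, it acts on $A\otimes\RR$ by affine maps, with $A$
acting by translations and with linear parts given by conjugation. These maps
are isometries for an invariant inner product. Their image is a
crystallographic group of dimension $n\ge2$ in which some linear part is
nontrivial. By Theorem~\ref{thm:rot}, both (i) and (ii) fail.
\end{proof}

\end{document}
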